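\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\oin}{\omega_{\mathrm{in}}}
\newcommand{\oout}{\omega_{\mathrm{out}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Total loss of Sobolev regularity]{Instantaneous total loss of Sobolev regularity for the 3D incompressible Euler equation}
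\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the vorticity of an incompressible Euler flow in $\R^3$ can lose all of its Sobolev regularity at once. Given $s\in(0,3/2)$, we find an initial vorticity, arbitrarily small in $H^s$, whose solution is global in time, has vorticity $\omega\in C([0,\infty);L^p)$ for every $p\in[1,\infty)$, and satisfies
\[
\omega(\cdot,t)\notin H^\beta\qquad\text{for all }\beta>0\text{ and all }t>0 .
\]
The solution is unique among weak solutions obeying the energy inequality. It can be chosen to be classical, or to have compactly supported vorticity. Global existence, uniqueness and total loss also hold for Baire generic axisymmetric swirl-free vorticities in $H^s$ supported in a ball. We prove analogous results in $\R^2$ for $s\in(0,1)$.
\end{abstract}
\maketitle

\section{Introduction}

The velocity $v$ of an ideal incompressible fluid in $\R^3$ obeys the Euler equations
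\begin{equation}\label{euler}
\p_tv+v\cdot\nabla v+\nabla P=0,\qquad \dv v=0 .
\end{equation}
In terms of $\omega:=\curl v$ and the Biot--Savart law they become
\begin{equation}\label{vort}
\p_t\omega+v\cdot\nabla\omega=\omega\cdot\nabla v,\qquad
v=v[\omega]:=-\frac1{4\pi}\int_{\R^3}\frac{(x-y)\times\omega(y)}{|x-y|^3}\ud y .
\end{equation}

The problem is locally well-posed for $\omega_0\in H^s$ with $s>3/2$ \cite{KP}, and Bourgain and Li \cite{BL} proved strong ill-posedness at $s=3/2$. Our subject is the amount of regularity that can be lost when $0<s<3/2$. In this range Luo \cite{Luo} obtained norm inflation in $H^s$. Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} then constructed small data in $H^s$ whose unique classical solution exists for a short time and lies in $H^\beta$ exactly when $\beta\le(s-ct)/(1+ct)$. The loss in their theorem tends to zero as $t\to0$. For examples based on shear flows, which have infinite energy in $\R^3$, or on non-unique weak solutions, see \cite{BT} and the discussion in \cite{CMO}.

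In two dimensions the critical space for the vorticity is $H^1$. Bounded vorticity can lose regularity only gradually \cite{BC,J}. For unbounded vorticity, C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} found solutions that start in $H^s$, $0<s<1$, and at once leave every $H^\beta$ with $\beta>s(2-s)/(2-s^2)$. Chen, Miao and Xie \cite{CMX} recently proved a gap loss for the SQG equation. Loss of all fractional derivatives is known for passive scalars, by work of Alberti, Crippa and Mazzucato \cite{ACM}, but there the velocity can be prescribed. We prove that it also occurs for the Euler equations.

Let $\mathcal S$ be the set of fields in $C_c^\infty(\R^3)$ of the form $\omega^\theta(r,z)e_\theta$ in cylindrical coordinates. These are vorticities of axisymmetric flows without swirl. They generate global smooth solutions, which we call \emph{regular}. For $\beta\in(0,1)$ we set
\begin{equation}\label{norm}
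[f]_\beta:=\sup_{B}\Big(\|f\|_{L^1(B)}+\sup_{0<|h|\le1}|h|^{-\beta}\|f(\cdot+h)-f\|_{L^1(B)}\Big),
\end{equation}
where $B$ runs over unit balls, and $[f]_\beta:=\infty$ if $f\notin L^1_{\rm loc}$. This quantity is controlled by the $H^\beta$ norm, and by the $W^{\beta,p}$ norm for any $p\in[1,\infty]$. The first theorem says that it can be inflated, for any $\beta>0$, by a perturbation that is small in an almost critical space.

\begin{thm}[Norm inflation near any regular solution]\label{thm_infl}
Let $\omega^\circ$ be a regular solution, let $q$ be a point of the symmetry axis outside $\supp\omega^\circ(0)$, and let $q(t)$ be its trajectory under $v[\omega^\circ]$. For every integer $n\ge4$ and every $\varepsilon>0$ there is a regular solution $\omega=\oout+\oin$ such that:
\begin{enumerate}
\item[(i)] $\oout(0)=\omega^\circ(0)$, while $\oin(0)$ vanishes near the axis and $\|\oin(0)\|_{H^{3/2-1/n}}\le\varepsilon$;
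\item[(ii)] for $t\in[0,n]$ we have $\supp\oin(t)\subset B(q(t),\varepsilon)$ and
\[
\|\oout-\omega^\circ\|_{H^n}+\|\omega-\omega^\circ\|_{L^1}+\|\omega-\omega^\circ\|_{L^n}\le\varepsilon;
\]
\item[(iii)] $[\omega(t)]_{1/n}>n$ for all $t\in[1/n,n]$.
\end{enumerate}
\end{thm}

For rough data we use the following class.

\begin{defn}[Admissible solution]\label{def_sol}
A weakly continuous map $v\colon[0,T]\to L^2$ is an \emph{admissible solution} if it solves \eqref{euler} in the sense of distributions and $\|v(t)\|_{L^2}\le\|v(0)\|_{L^2}$ for all $t$. We say that $\omega_0$ \emph{has a unique global solution} $v$ if $v\in C([0,\infty);L^2)$ has constant energy and, on each interval $[0,T]$, it is the only admissible solution with $v(0)=v[\omega_0]$.
\end{defn}

The next theorem is the main result of the paper.

\begin{thm}[Instantaneous total loss of Sobolev regularity]\label{thm_main}
Let $s\in(0,3/2)$ and $\varepsilon>0$. There is a divergence-free $\omega_0\in\bigcap_{s'<3/2}H^{s'}(\R^3)$ with $\|\omega_0\|_{H^s}\le\varepsilon$ which has a unique global solution. Its vorticity lies in $C([0,\infty);L^p)$ for all $p\in[1,\infty)$, and
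\begin{equation}\label{loss}
[\omega(t)]_\beta=\infty\qquad\text{for all }t>0,\ \beta\in(0,1).
\end{equation}
In particular $\omega(t)\notin H^\beta$ for all $t,\beta>0$. Either one of the following can be arranged in addition:
\begin{enumerate}
\item[(a)] the solution is classical: $\omega\in C^1([0,T];C^k(B))$ for all $T$, $k$ and all balls $B$;
\item[(b)] for every $t\ge0$, $\omega(t)$ is compactly supported and is smooth away from a single point.
\end{enumerate}
\end{thm}

Solutions of type (a) are classical in the sense of \cite{JMO}. Our uniqueness class contains every solution of \eqref{vort} with $\omega\in L^\infty_t(L^1\cap L^p)$, $p>3$ (see Section~\ref{sec_ws}), which is the setting of the uniqueness proof in \cite{JMO}. All such solutions keep their vorticity in $L^2$, so within that class the loss in Theorem~\ref{thm_main} is the largest possible. We do not address the endpoint $s=3/2$, or loss below $L^2$ in weaker classes.

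The phenomenon is also typical. Let $X^s$ be the closed subspace of $H^s(\R^3)$ formed by the fields $\omega^\theta(r,z)e_\theta$ supported in the closed unit ball.

\begin{thm}[Generic total loss]\label{thm_gen}
Let $s\in(0,3/2)$. Every $\omega_0$ in a dense $G_\delta$ subset of $X^s$ has a unique global solution, and this solution satisfies \eqref{loss}.
\end{thm}

Finally, the method lowers the threshold $s(2-s)/(2-s^2)$ of \cite{CMO} to zero.

\begin{thm}[Two dimensions]\label{thm_2d}
Theorem~\ref{thm_main} with alternative {\rm(a)} and Theorem~\ref{thm_gen} hold for scalar vorticities in $\R^2$, with $3/2$ replaced by $1$. Here $X^s$ consists of the functions in $H^s(\R^2)$ that have zero mean and are supported in the closed unit disc.
\end{thm}

\subsection{Ideas of the proof}

As in \cite{CMO,JMO}, a background vorticity $\phi$ acts on a perturbation $\psi$, and supercritical scaling makes the whole configuration small. Suppose that a planar configuration has size $\delta^{-C}$ in smooth norms and creates oscillations at length $\delta^{M/2}$. Shrinking it by a suitable power of $\delta$ makes it small in $H^s$. Its $H^\beta$ norm at later times is still large, provided $M$ is large in terms of $C$, $s$ and $\beta$. Total loss therefore follows if $M$ can be taken arbitrarily large \emph{with $C$ fixed}. A single shear, as in \cite{CMO}, or a single hyperbolic point, as in \cite{JMO}, gives a bounded ratio $M/C$. We stretch and fold the same fluid repeatedly instead.

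The perturbation $\psi$ is a tiny concentrated vortex surrounded by a faint cloud. The vortex turns the cloud with an angular velocity of order $\Lambda=\delta^{-1/2}$ that depends on the radius. In unit time, a radial displacement becomes an angular displacement $\Lambda$ times longer. Angular displacements are not amplified further, so they must be tilted.

The tilting is done by $\phi$, a train of $M$ vortex dipoles of width $\delta$. Each dipole passes the cloud in a time of order $\delta\ll\Lambda^{-1}$ and acts on it as an almost instantaneous linear shear. This shear is the gradient of the drift studied by Darwin \cite{Da}. Each passage gains another factor $\Lambda$ on most of the cloud, while adding a dipole changes the size of the data only by a constant factor. Alternating twists and kicks is the mechanism of Chirikov's standard map \cite{Ch}, and stirring by vortices goes back to Aref \cite{Ar}.

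The difficulty is that all errors are fixed powers of $\delta$, while the flow amplifies errors by $\Lambda^{M}$. So we never compare the flow with an approximate flow over the whole time interval. The dipoles are kept concentrated by an energy argument, for which we follow Meyer \cite{Me}. In the cloud we follow pairs of true trajectories and check a cone condition at each kick. Vorticity that leaks from the central vortex is handled with maximal functions, in the manner of Crippa and De Lellis \cite{CDL}.

The planar construction tolerates an arbitrary smooth ambient strain. We can therefore place it in the cross-section of a thin ring inside any regular solution, and remove the stretching of the ring by Lundgren's change of variables \cite{Lu}. Thin rings were used for norm inflation in \cite{Luo}. The gluing then needs only weak--strong stability. This route to generic uniqueness is known in two dimensions, see Lions \cite{Li} and Galeati \cite{Ga}. For generic growth in infinite time in subcritical spaces, see \cite{AS}.

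\subsection{Organization of the paper}
Section~\ref{sec_prel} contains notation and auxiliary estimates. Theorem~\ref{thm_infl} is proved in Section~\ref{sec_infl}, and Theorems~\ref{thm_main}--\ref{thm_2d} in Section~\ref{sec_glue}.

\section{Preliminaries}\label{sec_prel}

\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p$ norm. The plane is identified with $\CC$, so that $\nabla^\perp=i\nabla$ and symmetric trace-free matrices are the maps $h\mapsto a\bar h$ with $a\in\CC$. The Euclidean product is $x\cdot y$, and $\cos(x,y):=x\cdot y/(|x||y|)$. We set
\[
K(x):=\nabla^\perp\log|x|=i/\bar x ,
\]
so that $K*w$ is divergence-free with curl $2\pi w$. For a density $\mu$ we abbreviate $\iint f(x,x')\mu(x)\mu(x')\ud x\ud x'$ to $\iint f\,\mu\mu$. A \emph{trajectory} is an integral curve of the velocity field under discussion.

\subsection{Axisymmetric flows and the Cauchy formula}
For $\omega_0\in\mathcal S$ there is a unique solution with $v\in C([0,\infty);H^k)$ for all $k$, and $\omega(t)\in\mathcal S$ for all $t$ \cite{UY,SY}. We identify the meridional half-plane with $\{z+ir:r>0\}$, and call $v^z+iv^r$ the \emph{meridional velocity}. Its planar curl is $\omega^\theta$ and its planar divergence is $-v^r/r$.

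If $f(0)\in\mathcal S$ and $\p_tf+v\cdot\nabla f=f\cdot\nabla v$, then $f=f^\theta e_\theta$, and the Cauchy formula says that $f^\theta/r$ is constant along trajectories. Equivalently,
\begin{equation}\label{cauchy}
\p_tf^\theta+\p_z(v^zf^\theta)+\p_r(v^rf^\theta)=0 .
\end{equation}

\subsection{Weak--strong stability}\label{sec_ws}
Let $v$ be regular and $\tilde v$ admissible. Testing the equation for $\tilde v$ with $v$, and using the energy inequality and Gronwall's lemma, gives the classical estimate (see \cite[Chapter~4]{Li})
\begin{equation}\label{ws}
\|\tilde v(t)-v(t)\|_2\le\|\tilde v(0)-v(0)\|_2\exp\int_0^t\|\nabla v\|_\infty .
\end{equation}
A solution of \eqref{vort} with $\omega\in L^\infty_t(L^1\cap L^p)$, $p>3$, is admissible. Indeed $v\in L^\infty_t(H^1\cap L^\infty)$, so $v\cdot\nabla v$ and $\p_tv$ lie in $L^\infty_tL^2$, and the energy is conserved.

\subsection{Fractional regularity}
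The quantity $[f]_\beta$ is nondecreasing in $\beta$. By the Kolmogorov--Riesz theorem, a sequence on which it is bounded has a subsequence converging in $L^1_{\rm loc}$, and the bound passes to the limit. Hence
\begin{equation}\label{closed}
\mathcal K_n:=\{v\in L^2:[\curl v]_{1/n}\le n\}\quad\text{is closed in }L^2 .
\end{equation}

\subsection{Embeddings and nonlocal estimates}
In $\R^3$ we use the standard bounds
\begin{equation}\label{bs3}
\|v[f]\|_2\lec\|f\|_{6/5},\qquad \|\nabla v[f]\|_4\lec\|f\|_4,\qquad \|v[f]\|_\infty\lec\|f\|_1+\|f\|_4,
\end{equation}
and the inequality of Beale, Kato and Majda \cite{BKM},
\begin{equation}\label{bkm}
\|\nabla v[f]\|_\infty\lec1+\|f\|_2+\|f\|_\infty\log(2+\|f\|_{H^2}).
\end{equation}
In $\R^2$ we use
\begin{equation}\label{bs2}
\|K*f\|_\infty\lec\|f\|_1^{1/2}\|f\|_\infty^{1/2},\qquad \|K*f\|_4+\|\nabla (K*f)\|_{4/3}\lec\|f\|_{4/3}.
\end{equation}
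The Hardy--Littlewood maximal operator $\mathcal M$ is bounded on $L^{4/3}$, and every $f\in C^1(\R^2)$ satisfies (see \cite{Ha})
\begin{equation}\label{max}
|f(y)-f(y')|\lec|y-y'|\big(\mathcal M|\nabla f|(y)+\mathcal M|\nabla f|(y')\big).
\end{equation}

\begin{lem}[Thin rings]\label{lem_ring}
Let $L\ge1$, $R\ge100L$ and $w\in C_c^\infty(B(0,2L))$. Let $u(x)$ be the meridional velocity at the point $iR+x$ generated by $\omega^\theta(iR+x):=2\pi w(x)$. Then
\[
\|u-K*w\|_{C^1(B(0,3L))}\lec_LR^{-1/2}\|w\|_\infty .
\]
\end{lem}

\begin{proof}
Let $\|w\|_\infty=1$ and $|x|\le R/2$, and write $r=R+x_2$, $r'=R+x_2'$. By \eqref{vort},
\[
|u(x)|\lec\int|w(x')|\int_{-\pi}^\pi\frac{r'\ud\theta}{|x-x'|^2+4rr'\sin^2(\theta/2)}\ud x'\lec\int\frac{|w(x')|}{|x-x'|}\ud x'\lec_L\frac1{1+|x|}.
\]
The same bound holds for $K*w$. The field $g:=u-K*w$ has $\curl g=0$ and $\dv g=-u_2/r$. The Cauchy--Pompeiu formula for $\bar g$ on $B(0,R/2)$ therefore gives $|g|\lec_LR^{-1}\log R$ on $B(0,5L)$. Interior elliptic estimates give the same bound in $W^{1,4}(B(0,4L))$. So $u=K*w+g$ is bounded in this space, and $\dv g$ is $O_L(R^{-1})$ in it. A second interior estimate gives $g=O_L(R^{-1}\log R)$ in $W^{2,4}(B(0,3L))$, which embeds in $C^1$.
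\end{proof}

\subsection{A rearrangement estimate}
Let $\mu_\kappa$ be the uniform probability density on a disc of radius $\kappa$. For a compactly supported probability density $\mu\le1/(\pi\kappa^2)$, set
\[
W(\mu):=\iint\log|x-x'|\,\mu\mu,\qquad D:=W(\mu)-W(\mu_\kappa).
\]
The defect $D$ is invariant under dilations. The following is an elementary variant of the stability estimates in \cite{YY,Me}.

\begin{lem}\label{lem_riesz}
We have $D\ge0$. If $\mu$ has centre of mass $X$ and is supported in $B(X,\rho)$, where $\rho\ge\kappa$ and $4\rho D\le\kappa$, then
\[
\int_{|x-X|>9\kappa}\mu\le2D,\qquad\Big|\int(x-X)^2\mu\Big|\lec\kappa^2\sqrt D+\rho^2D .
\]
Here $(x-X)^2$ is the complex square.
\end{lem}

\begin{proof}
Take $\kappa=1$ and write $r=|x-x'|$. Let $k$ be nondecreasing and constant for large $r$, with at most a logarithmic singularity at $0$. Apply the Riesz rearrangement inequality to the kernel $k(\infty)-k(|x|)$, and then the bathtub principle to each factor \cite[Theorems~3.7 and~1.14]{LL}. This gives
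\begin{equation}\label{riesz}
\iint k(r)\,\mu\mu\ge\iint k(r)\,\mu_1\mu_1 .
\end{equation}
With $k=\log\min(r,2)$ the right side is $W(\mu_1)$, so $\iint\log_+(r/2)\,\mu\mu\le D$. Thus $D\geq0$, and there is $x_0\in\supp\mu$ with $\int_{|x-x_0|>4}\mu\le2D$. Then $|X-x_0|\le4+4\rho D\le5$, which proves the first bound.

Next take $k=\log\tilde r-\tilde r^2/648$ with $\tilde r=\min(r,18)$. Since $\iint r^2\mu_1\mu_1=1$, \eqref{riesz} yields $\iint\tilde r^2\mu\mu\le1+648D$. Let $\mu'$ be the normalized restriction of $\mu$ to $B(X,9)$, and let $\Sigma$ be its covariance matrix. As $D\le1/4$,
\[
\tr\Sigma=\frac12\iint r^2\mu'\mu'\le\frac12+CD .
\]
An area-preserving linear map turns $\Sigma$ into $\sqrt{\det\Sigma}\,\mathrm{Id}$. Since $\mu'\le(1-2D)^{-1}/\pi$, the bathtub principle gives $2\sqrt{\det\Sigma}\ge(1-2D)/2$. Hence
\[
\Big|\frac12\iint(x-x')^2\mu'\mu'\Big|^2=(\tr\Sigma)^2-4\det\Sigma\lec D .
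\]
Finally $\int(x-X)^2\mu=\frac12\iint(x-x')^2\mu\mu$, and pairs with a point outside $B(X,9)$ contribute $O(\rho^2D)$.
\end{proof}

\section{Proof of Theorem~\ref{thm_infl}}\label{sec_infl}

Most of the work goes into a planar statement. What matters in it is that the exponent $500$ does not depend on $M$. None of the numerical exponents is optimized.

\begin{prop}[Planar norm inflation]\label{prop}
Let $0<T_1<T$, $\alpha\in C^\infty([0,T];\CC)$ and $M\in\mathbb N$. There is $L\ge1$ such that for every sufficiently small $\delta>0$ there exist $w_0\in C_c^\infty(B(0,L))$ with $\|w_0\|_{C^2}\le\delta^{-500}$, and a real number $h_0\in(0,\delta^{M/2})$, with the following property. Suppose that $T'\in(0,T]$, that $w$ and $E$ are smooth and compactly supported on $\CC\times[0,T']$, and that
\begin{equation}\label{model}
\p_tw+\dv(uw)=0,\qquad u=K*w+\alpha(t)\bar x+E,\qquad w(0)=w_0,\qquad\|E(t)\|_{C^1}\le\delta^{500}.
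\end{equation}
Then $\supp w(t)\subset B(0,L)$ for $0\le t\le T'$, and
\begin{equation}\label{shift}
\|w(\cdot+h_0,t)-w(\cdot,t)\|_1\ge\delta^{500}\qquad\text{whenever }T_1\le t\le T'.
\end{equation}
\end{prop}

In Sections~\ref{sec_back} and~\ref{sec_pert}, constants may depend on $T_1,T,\alpha,M$, but not on $\delta,T',E$. The symbol $o(1)$ refers to $\delta\to0$, with the same uniformity. Fix times $0<t_1<\dots<t_M<T_1$, and set
\[
\Lambda:=\delta^{-1/2},\qquad\tau:=\delta^{3/4},\qquad\kappa:=\delta^{40},\qquad\ell:=\delta^{210}.
\]
Let $b$ be a large constant, to be fixed in Section~\ref{sec_pert}. Until then, implicit constants are independent of $b$, and $\delta$ is small in terms of $b$. Define $\xi(t)$ and $c_1(t),\dots,c_M(t)$ by
\begin{equation}\label{ideal}
\dot\xi=\alpha\bar\xi,\quad\xi(0)=1,\qquad\qquad\dot c_k=\alpha\bar c_k+K(\xi),\quad c_k(t_k)=b\delta\,\xi(t_k).
\end{equation}
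Then $|\xi|\sim1$ and $|c_k-b\delta\xi|\lec|t-t_k|$. The map $h\mapsto\alpha\bar h$ is trace-free and $\det(\xi,K(\xi))=1$, so $\det(\xi,c_k)=t-t_k$. It follows that
\begin{equation}\label{sep}
|c_k(t)|\sim b\delta+|t-t_k|,\qquad|c_k(t)-c_l(t)|\gec1\quad(k\ne l).
\end{equation}
Choose $L$, independent of $\delta$, with $|c_k|+1\le L$ on $[0,T]$ for all $k$.

Let $\varphi$ be the uniform probability density on $B(0,\kappa+\kappa^4/2)$, convolved with a standard radial mollifier supported in $B(0,\kappa^4/2)$. Fix an even probability density $\chi\in C_c^\infty(B(0,2))$ that is a positive multiple of $1+y_2$ on the disc $B(1,1/2)$. Set
\[
\mu_k^\pm(x,0):=\delta^{-4}\varphi\Big(\frac{x-c_k(0)\mp\delta\xi(0)}{\delta^2}\Big),\qquad
\nu_0(y):=(1-\delta^6)\,\delta^{-6}\chi(y/\delta^3)+\delta^6\chi(y).
\]
We take $w_0:=\phi(0)+\psi(0)$, where
\begin{equation}\label{data}
\phi:=2\delta\sum_{k=1}^M(\mu_k^--\mu_k^+),\qquad\psi(x,0):=\Lambda\nu_0(x/\ell).
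\end{equation}
Then $\|\phi(0)\|_{C^2}\lec\delta^{-407}$ and $\|\psi(0)\|_{C^2}\lec\delta^{-433}$, as required.

Given a solution of \eqref{model}, we let $\mu_k^\pm$ and $\psi$ evolve by the continuity equation with velocity $u$, so that $w=\phi+\psi$ at all times. Since $\dv u=\dv E$,
\begin{equation}\label{jac}
\text{the flow of $u$ has Jacobian }1+O(\delta^{500}).
\end{equation}
Together with $\varphi\le(1+\kappa^3/2)^{-2}/(\pi\kappa^2)$ and \eqref{bs2}, this gives
\begin{equation}\label{apriori}
\mu_k^\pm\le\frac1{\pi\kappa^2\delta^4},\qquad\|\psi\|_\infty\lec\Lambda\delta^{-6},\qquad\|K*\psi\|_\infty\lec\Lambda\ell\delta^{-3}\le\delta^{206}.
\end{equation}

\subsection{The background vorticity $\phi$}\label{sec_back}

Each vortex in a dipole feels a strain of order $\delta^{-1}$, so Gronwall's lemma would cost a factor $e^{C/\delta}$. The following lemma avoids this loss. Its two ingredients, the energy defect and the Hamiltonian relative to the centre, come from \cite{Me}. We give a proof because we need external fields that are not divergence-free.

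\begin{lem}[Confinement]\label{lem_conf}
Let $\kappa>0$ be sufficiently small and $T_0\le\kappa^{-1/10}$. Let $\mu$ be a smooth, compactly supported probability density on $\CC$ for $t\in[0,T_0]$, with centre of mass $X(t)$. Suppose that it solves the continuity equation with velocity $\pm K*\mu+\nabla^\perp S+E'$, where $S$ and $E'$ are smooth. Assume that in $B(X(t),1)$
\[
\Delta S=0,\qquad|\nabla S|+|\p_t\nabla S|\le1,\qquad|E'|\le\kappa^5 .
\]
Assume also that $\mu\le1/(\pi\kappa^2)$ at all times, and that $\supp\mu(0)$ lies in a closed disc of radius $\kappa+\kappa^4$. Then $\supp\mu(t)\subset B(X(t),\kappa^{1/4})$ on $[0,T_0]$.
\end{lem}

\begin{proof}
Constants in this proof are absolute. After dilation to unit scale, $\mu(0)$ is within $O(\kappa^3)$ in $L^1$ of the uniform density on a unit disc, and both densities have bounded logarithmic potentials on their supports. Hence $D(0)\lec\kappa^3$. Put $\rho:=\kappa^{1/4}$, and consider an initial time interval on which
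\begin{equation}\label{boot}
D\le\kappa^{14/5},\qquad\supp\mu\subset B(X,\rho).
\end{equation}
By continuity it suffices to improve both bounds.

Lemma~\ref{lem_riesz} gives $|\int(x-X)^2\mu|+\int|x-X|^3\mu\lec\kappa^3$. The quadratic Taylor term of a harmonic function at $X$ has the form $\re(c(x-X)^2)$. Therefore
\begin{equation}\label{mean}
\int f\mu=f(X)+O(\kappa^3)\qquad\text{for }f=S,\ \p_tS,\ \nabla S .
\end{equation}
Since $K$ is odd, we get $\dot X=\nabla^\perp S(X)+O(\kappa^3)$, and so $\frac{\mathrm d}{\mathrm dt}S(X,t)=\p_tS(X,t)+O(\kappa^3)$. Let $\Psi:=\pm\log|\cdot|*\mu+S$. The velocity is $\nabla^\perp\Psi+E'$, and $|\nabla\Psi|\lec\kappa^{-1}$ on $\supp\mu$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\Big(\pm\frac12W(\mu)+\int S\mu-S(X,t)\Big)=\int\nabla\Psi\cdot E'\mu+\int\p_tS\,\mu-\p_tS(X,t)+O(\kappa^3)=O(\kappa^3).
\]
Integrating and using \eqref{mean} again, we obtain $D\lec\kappa^{29/10}$. This improves the first bound.

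Now let $X+y$ be a trajectory with $\rho/4\le|y|\le\rho$. Split $\mu$ at distance $9\kappa$ from $X$. Lemma~\ref{lem_riesz} and \eqref{bs2} give
\[
|K*\mu(X+y)-K(y)|\lec\kappa\rho^{-2}+D\rho^{-1}+\kappa^{-1}\sqrt D\lec\kappa^{2/5}.
\]
Thus $\dot y=\nabla^\perp H+O(\kappa^{2/5})$, where
\[
H(y,t):=\pm\log|y|+S(X+y,t)-S(X,t)-\nabla S(X,t)\cdot y=\pm\log|y|+O(\rho^2).
\]
We have $|\p_tH|\lec\rho^2$ and $|\nabla H|\lec\rho^{-1}$. So $H$ changes along the trajectory at a rate $O(\kappa^{3/20})$, and by $O(\kappa^{1/20})$ in total. No trajectory can therefore pass from $|y|=\rho/4$ to $|y|=\rho/2$, which improves the second bound.
\end{proof}

\begin{lem}[Motion of the dipoles]\label{lem_dip}
On $[0,T']$ we have $\supp\mu_k^\pm\subset B(c_k\pm\delta\xi,C\delta^2)$.
\end{lem}

\begin{proof}
By continuity we may assume the inclusion with $\delta^{3/2}$ in place of $C\delta^2$. Enumerate the $2M$ densities as $\mu_j$, with centres $X_j$ and coefficients $\Gamma_j\in\{-2\delta,2\delta\}$ in \eqref{data}. By \eqref{sep}, their supports are at mutual distance $\gec\delta$. Fix $j$ and write $u=\Gamma_jK*\mu_j+\nabla^\perp S+E'$, where
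\[
S:=\sum_{l\ne j}\Gamma_l\log|\cdot|*\mu_l+\tfrac12\im(\alpha\bar x^2),\qquad E':=K*\psi+E .
\]
In $B(X_j,\delta^2)$ the function $S$ is harmonic and $|\nabla S|\lec1$. For $x$ in this disc and $l\ne j$,
\[
\p_t(K*\mu_l)(x)=-\int\nabla K(x-x')u(x')\mu_l(x')\ud x'.
\]
On $\supp\mu_l$ we have $u=\Gamma_lK*\mu_l+O(1)$, and the bounded part contributes $O(\delta^{-2})$. By symmetrization, the other part contributes
\[
-\frac{\Gamma_l}2\iint\big(\nabla K(x-x')-\nabla K(x-x'')\big)K(x'-x'')\,\mu_l(x')\mu_l(x'')\ud x'\ud x''=O(\delta\cdot\delta^{-3}).
\]
Hence $|\p_t\nabla S|\lec\delta^{-1}$.

Take $\delta^2$ as the unit of length and $\delta^3/2$ as the unit of time. Velocities are then multiplied by $\delta/2$, the coefficient $\Gamma_j$ becomes $\pm1$, and the time interval has length at most $2T\delta^{-3}\le\kappa^{-1/10}$. By \eqref{apriori}, Lemma~\ref{lem_conf} applies. In the original units it gives $\supp\mu_j\subset B(X_j,\delta^{12})$. Consequently
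\[
\dot X_j=\sum_{l\ne j}\Gamma_lK(X_j-X_l)+\alpha\bar X_j+O(\delta^{11}).
\]
Write the centres of $\mu_k^\pm$ as $\tilde c_k\pm\delta\xi_k$. By \eqref{sep}, the field of any other pair is $O(\delta^2)$ in $C^1$ near $c_k$. Therefore
\[
\dot\xi_k=\alpha\bar\xi_k+O(\delta^2),\qquad\dot{\tilde c}_k=\alpha\overline{\tilde c_k}+K(\xi_k)+O(\delta^2).
\]
Comparison with \eqref{ideal} gives $|\xi_k-\xi|+|\tilde c_k-c_k|\lec\delta^2$.
\end{proof}

Let $F:=K*\phi$. For large $b$, Lemma~\ref{lem_dip} and \eqref{sep} show that $\phi$ vanishes in $B(0,\delta)$, so $F$ is antiholomorphic there. The two vortices of a pair have opposite coefficients, so the mean value theorem gives
\begin{equation}\label{F}
\|\nabla^jF(t)\|_{L^\infty(B(0,\delta))}\lec\sum_{k=1}^M\frac{\delta^2}{(b\delta+|t-t_k|)^{2+j}},\qquad j=0,1,2 .
\end{equation}

\subsection{The perturbation vorticity $\psi$}\label{sec_pert}

While a trajectory $x(t)$ stays in $B(0,\delta)$, we have $|\dot x|\le|\alpha||x|+|F|+\delta^{200}$. By \eqref{F} the time integral of $|F|$ is $O(\delta/b)$. So trajectories that start in $\supp\psi(0)$ satisfy $|x(t)|\lec\delta/b$. We now fix $b$ so large that Lemma~\ref{lem_drift} below applies and
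\begin{equation}\label{where}
\supp\psi(t)\subset B\big(0,\tfrac12\delta\min_{[0,T]}|\xi|\big)\subset B(0,\delta/2).
\end{equation}
From now on constants may depend on $b$. Lemma~\ref{lem_dip} and \eqref{where} prove the claim about $\supp w$ in Proposition~\ref{prop}. It remains to prove \eqref{shift}, so we assume $T'\ge T_1$.

Let $Y(t)$ be the centre of mass of $\psi$, so that $Y(0)=0$. Define $a(t)\in\CC$ by $\nabla F(Y(t),t)h=a(t)\bar h$. By \eqref{F},
\begin{equation}\label{a}
|a(t)|\lec\sum_k\delta^2(\delta+|t-t_k|)^{-3},\qquad\int_0^{T'}|a|\ud t\lec1 .
\end{equation}

\subsubsection{The passage of one dipole}
In its own frame, a normalized point dipole generates the velocity
\[
V(Z):=2K(Z+1)-2K(Z-1)-i=-i-\frac{4i}{\bar Z^2-1}.
\]

\begin{lem}\label{lem_drift}
Let $b$ exceed a suitable absolute constant. Suppose that $Z'=V(Z)$ and $|Z(\sigma)+b+i\sigma|\le1$ for all $\sigma\in\R$. Then the linear map $A\colon h(-\infty)\mapsto h(+\infty)$ defined by $h'=\nabla V(Z)h$ is not a rotation.
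\end{lem}

\begin{proof}
The solution $h=V(Z)$ tends to $-i$ at both ends, so $A$ has a nonzero fixed vector. It therefore suffices to show that $A\ne\mathrm{Id}$. The equation reads $h'=\mathsf a\bar h$, where $\mathsf a=8i\bar Z(\bar Z^2-1)^{-2}$ and $\|\mathsf a\|_1\lec b^{-2}$. Picard iteration gives $Ah=p_1h+p_2\bar h$, with
\[
p_1=1+\iint_{\sigma'<\sigma}\mathsf a(\sigma)\overline{\mathsf a(\sigma')}\ud\sigma'\ud\sigma+O(b^{-8}).
\]
Uniformly in $\sigma$ we have $b^3\mathsf a(b\sigma)=-8i(1-i\sigma)^{-3}(1+O(b^{-1}))$. The primitive of $-8i(1-i\sigma)^{-3}$ that vanishes at $-\infty$ is $-4(1-i\sigma)^{-2}$. Thus
\[
b^4(p_1-1)=32i\int_\R\frac{1+i\sigma}{(1+\sigma^2)^3}\ud\sigma+O(b^{-1})=12\pi i+O(b^{-1})\ne0 .\qedhere
\]
\end{proof}

Let $A_k$ be the map $h(t_k+\tau)\mapsto h(t_k-\tau)$ defined by $\dot h=a(t)\bar h$. It has determinant one.

\begin{lem}[The kicks]\label{lem_kick}
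There is $c>0$ such that $1+c\le\|A_k\|\le c^{-1}$ for all $k$ and all small $\delta$.
\end{lem}

\begin{proof}
The upper bound follows from \eqref{a}. Suppose that $\|A_k\|\to1$ for some $k$, along a sequence of solutions of \eqref{model} with $\delta\to0$. Put
\[
\xi_*:=\xi(t_k),\qquad t=t_k+\delta|\xi_*|^2\sigma,\qquad Z_\delta(\sigma):=\frac{Y(t)-c_k(t)}{\delta\xi_*}.
\]
The following statements hold locally uniformly in $\sigma$. By \eqref{ideal}, $\dot c_k=K(\xi_*)+o(1)$ and $c_k/(\delta\xi_*)=b+i\sigma+o(1)$. So $|Z_\delta+b+i\sigma|\le1$ by \eqref{where}. The support of $\psi$ has diameter $O(\delta^{200})$, by \eqref{apriori}, \eqref{F} and Gronwall's lemma. Hence $\dot Y=F(Y)+o(1)$. Lemma~\ref{lem_dip} and the identity $\bar\xi_*K(\xi_*Z)=K(Z)$ now give
\[
Z_\delta'=V(Z_\delta)+o(1),\qquad\delta\bar\xi_*^{\,2}a(t)=\p_{\bar Z}V(Z_\delta)+o(1).
\]
A subsequence of $Z_\delta$ thus converges to a curve $Z$ as in Lemma~\ref{lem_drift}.

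For $\tilde h=h/\xi_*$, the equation $\dot h=a\bar h$ becomes $\tilde h'=\delta\bar\xi_*^{\,2}a\,\overline{\tilde h}$. By \eqref{a} this coefficient is $O((1+|\sigma|)^{-3})$ when $|t-t_k|\le\tau$, and $\tau/\delta\to\infty$. By dominated convergence, $A_k^{-1}$ tends to the conjugate of $A$ by a rotation. A $2\times2$ matrix of determinant one has the same norm as its inverse, and this norm equals $1$ only for rotations. This contradicts Lemma~\ref{lem_drift}.
\end{proof}

\subsubsection{The velocity near the perturbation}
We pass to the variable $y:=(x-Y(t))/\ell$ and write $\psi(x,t)=\Lambda\nu(y,t)$. Then $\nu$ is a probability density with $\nu(0)=\nu_0$. Let $U:=F+\alpha\bar x+E$. The self-induced velocity does not change the second moment of $\nu$, because $K$ is odd and $y\cdot K(y)=0$ (cf.\ \cite{MP}). Hence
\[
\frac{\mathrm d}{\mathrm dt}\int|y|^2\nu\le2\|\nabla U\|_{L^\infty(B(0,\delta))}\int|y|^2\nu .
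\]
By \eqref{F} the coefficient has bounded time integral. Together with \eqref{apriori}, this gives
\begin{equation}\label{moment}
\int|y|^2\nu\lec\delta^6,\qquad\|\nu\|_\infty\lec\delta^{-6}.
\end{equation}
Fix a constant $C_1\ge1+\int_0^{T'}(|\alpha|+|a|)$. Set $\rho_0:=2e^{C_1}$ and $\Omega:=\{\rho_0^{-1}\le|y|\le\rho_0\}$.

\begin{lem}[Velocity error estimate]\label{lem_G}
In $\Omega$, trajectories obey
\begin{equation}\label{yeq}
\dot y=\Lambda K(y)+(\alpha+a)\bar y+f(y,t),
\end{equation}
and there is a Borel function $G\ge0$, vanishing outside $\Omega$, with $\|G(t)\|_1\lec\delta^2$ and
\[
|f(y,t)|\le G(y,t),\qquad|f(y,t)-f(y',t)|\le|y-y'|\big(G(y,t)+G(y',t)\big)\qquad(y,y'\in\Omega).
\]
\end{lem}

\begin{proof}
Let $0\le\eta\le1$ be a smooth cutoff, supported in $B(0,1/(2\rho_0))$ and equal to $1$ near $0$. Then $f=f_1+f_2+f_3$, where
\[
f_1=\frac{U(Y+\ell y)-\dot Y}\ell-(\alpha+a)\bar y,\qquad f_2=\Lambda\big(K*(\eta\nu)-K\big),\qquad f_3=\Lambda K*((1-\eta)\nu).
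\]
Since $\dot Y=\int U(Y+\ell y)\nu\ud y$, \eqref{F} and \eqref{moment} give $|f_1(0)|\lec\delta^{-1}\delta^3$. They also give $|\nabla f_1|\lec\ell\delta^{-2}+\delta^{500}$ for $|y|\le\rho_0$. By \eqref{moment}, $\int|y|\nu\lec\delta^3$ and $\|(1-\eta)\nu\|_1\lec\delta^6$. Hence $\|f_2\|_{C^1(\Omega)}\lec\Lambda\delta^3$.

Interpolation gives $\|(1-\eta)\nu\|_{4/3}\lec\delta^{9/2}\delta^{-3/2}=\delta^3$. So $\|f_3\|_4+\|\nabla f_3\|_{4/3}\lec\Lambda\delta^3$ by \eqref{bs2}. In view of \eqref{max}, we can take $G:=C(\delta^2+|f_3|+\mathcal M|\nabla f_3|)$ on $\Omega$.
\end{proof}

\subsubsection{The particle trajectories}
Call a trajectory $y(t)$ \emph{good} if $\int_0^{T'}G(y(t),t)\ud t\le\delta$. By \eqref{jac}, Lemma~\ref{lem_G} and Chebyshev's inequality,
\begin{equation}\label{bad}
\text{at each time, the trajectories that are not good occupy a $y$-area }O(\delta).
\end{equation}
In $\Omega$ we have $|\frac{\mathrm d}{\mathrm dt}\log|y||\le|\alpha|+|a|+\rho_0G$. A good trajectory with $y(0)\in B(1,1/4)$ therefore satisfies $\frac34e^{-C_1}\le|y|\le\frac54e^{C_1}$ throughout. In particular it stays in $\Omega$, at distance $\gec1$ from $\p\Omega$.

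Fix $t_*\in[T_1,T']$, and let $h_*:=\delta^2\Lambda^{-M-1}$.

\begin{lem}[Separation backward in time]\label{lem_sep}
Let $\gamma\in(0,1)$. Let $y,y'$ be good trajectories with $y(0)\in B(1,1/4)$ and $y'(t_*)=y(t_*)+h_*$. Writing $y_k:=y(t_k+\tau)$, suppose that
\begin{equation}\label{cone}
|\cos(1,y(t_*))|\ge\gamma,\qquad|\cos(A_k(iy_k),A_ky_k)|\ge\gamma\quad(1\le k\le M).
\end{equation}
If $\delta$ is small in terms of $\gamma$, then $h:=y'-y$ satisfies $|h(0)|\sim_\gamma\delta^2$ and $\cos(h(0),y(0))=o(1)$.
\end{lem}

\begin{proof}
We work backward from $t_*$ for as long as $|h|\le\delta$, so that the segment $[y,y']$ lies in $\Omega$. The estimates below give $|h|\lec\Lambda^{M+1}h_*=\delta^2$, so this restriction is never reached. Put $G_0(t):=G(y(t),t)+G(y'(t),t)$, and note that $\int G_0\le2\delta$. Removing the intervals $(t_k-\tau,t_k+\tau)$ from $[0,t_*]$ leaves $M+1$ \emph{quiet intervals}, each of length $\sim1$.

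\medskip\noindent\textbf{Step 1. Averaging the ambient strain.}
Define
\[
I:=\log|y|+\frac{\im(\alpha\bar y^2)}{2\Lambda}-\frac{|y|^2\re(\dot\alpha\bar y^2)}{4\Lambda^2},\qquad\Theta:=\arg y-\frac{\re(\alpha\bar y^2)}\Lambda .
\]
Let $\mathcal L_0:=\p_t+(\alpha\bar y)\cdot\nabla$ and $\mathcal L:=\Lambda|y|^{-2}\p_\vartheta+\mathcal L_0$, where $\vartheta=\arg y$. We have
\[
\p_\vartheta\bar y^2=-2i\bar y^2,\qquad\mathcal L_0\log y=\alpha\bar y^2/|y|^2,\qquad\mathcal L_0\im(\alpha\bar y^2)=\im(\dot\alpha\bar y^2).
\]
These identities give, with errors measured in $C^1(\Omega)$,
\begin{equation}\label{nf}
\mathcal LI=O(\Lambda^{-2}),\qquad\mathcal L\Theta=\frac{\Lambda-\im(\alpha\bar y^2)}{|y|^2}+O(\Lambda^{-1})=\Lambda e^{-2I}+O(\Lambda^{-1}).
\end{equation}
Let $\zeta=\zeta_1+i\zeta_2$ be the increment of $I+i\Theta$ along the segment from $y$ to $y'$. Then $\zeta=(h/y)(1+o(1))$, so
\begin{equation}\label{zeta}
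|\zeta|\sim|h|,\qquad\zeta_1/|\zeta|=\cos(h,y)+o(1).
\end{equation}
By \eqref{yeq}, \eqref{nf} and the mean value theorem, there is a positive function $\varkappa(t)\sim\Lambda$ such that
\begin{equation}\label{zetaeq}
|\dot\zeta_1|\lec g|\zeta|,\qquad|\dot\zeta_2+\varkappa\zeta_1|\lec(g+\Lambda^{-1})|\zeta|,\qquad\text{where }g:=\Lambda^{-2}+|a|+G_0 .
\end{equation}

\medskip\noindent\textbf{Step 2. A quiet interval.}
Parametrize a quiet interval $[t^-,t^+]$ by $\sigma=t^+-t$, and let $d(\sigma)$ be the distance to its endpoints. By \eqref{a}, $|a|\lec\delta^2(\tau+d)^{-3}$ there. Hence
\begin{equation}\label{gint}
\int(1+\Lambda d)g\ud\sigma\lec\Lambda^{-1}+\delta^2\tau^{-2}+\Lambda\delta^2\tau^{-1}+\Lambda\delta\lec\delta^{1/2}.
\end{equation}
For $0\le\sigma'\le\sigma$, the larger of $\sigma'$ and $\sigma-\sigma'$ is at most $\sigma$, and the smaller is at most $d(\sigma')$. So
\[
(1+\Lambda(\sigma-\sigma'))(1+\Lambda\sigma')\le(1+\Lambda\sigma)(1+\Lambda d(\sigma')).
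\]
Let $N(\sigma):=\sup_{\sigma'\le\sigma}|\zeta(\sigma')|/(1+\Lambda\sigma')$. Integrating \eqref{zetaeq} and using \eqref{gint}, we get
\[
\begin{split}
\Big|\zeta(\sigma)-\zeta(0)-i\zeta_1(0)\int_0^\sigma\varkappa\Big|
&\lec\int_0^\sigma\big((1+\Lambda(\sigma-\sigma'))g+\Lambda^{-1}\big)|\zeta|\ud\sigma'\\
&\lec\delta^{1/2}(1+\Lambda\sigma)N(\sigma).
\end{split}
\]
It follows that $N\lec|\zeta(0)|$, so $|h|\lec\Lambda|h(t^+)|$ on the whole interval. It also follows that the value of $\zeta$ at $t^-$ is $i\zeta_1(0)\int\varkappa+o(\Lambda|\zeta(0)|)$, where $\int\varkappa\sim\Lambda$. By \eqref{zeta},
\begin{equation}\label{quiet}
|\cos(h,y)(t^+)|\ge\gamma/2\quad\Longrightarrow\quad|h(t^-)|\sim_\gamma\Lambda|h(t^+)|\ \text{ and }\ \cos(h,y)(t^-)=o(1).
\end{equation}

\medskip\noindent\textbf{Step 3. A kick.}
On $[t_k-\tau,t_k+\tau]$, \eqref{yeq} gives
\[
\dot y=a\bar y+O(\Lambda+G_0),\qquad\dot h=a\bar h+O\big((\Lambda+G_0)|h|\big).
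\]
Since $\Lambda\tau+\int G_0=o(1)$ and $\int|a|\lec1$, the length $|h|$ changes by a bounded factor on this interval, and
\[
y(t_k-\tau)=A_ky_k+o(1),\qquad h(t_k-\tau)=A_kh(t_k+\tau)+o(|h(t_k+\tau)|).
\]
Suppose that $\cos(h,y)=o(1)$ at time $t_k+\tau$. Then $h/|h|=\pm iy_k/|y_k|+o(1)$ at that time, and \eqref{cone} gives $|\cos(h,y)|\ge\gamma/2$ at time $t_k-\tau$.

By \eqref{cone}, the hypothesis of \eqref{quiet} holds at $t_*$. We may therefore alternate Steps~2 and~3 down to time $0$. Each of the $M+1$ quiet intervals multiplies $|h|$ by a factor $\sim_\gamma\Lambda$, and the lemma follows.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop}}
If $\vartheta$ is the angle between $y$ and a principal axis of $A_k^TA_k$, then
\[
|A_k(iy)\cdot A_ky|=\tfrac12\big(\|A_k\|^2-\|A_k\|^{-2}\big)|y|^2|\sin2\vartheta| .
\]
By Lemma~\ref{lem_kick}, each of the $M+1$ conditions in \eqref{cone} therefore fails only on a subset of $\Omega$ of area $O(\gamma)$.

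By \eqref{jac}, the trajectories starting in $B(1,1/4)$ occupy an area at least $\pi/32$ at time $t_*$. Discard those that are not good, those for which the trajectory through $y(t_*)+h_*$ is not good, and those that violate \eqref{cone}. By \eqref{jac} and \eqref{bad}, this removes an area $O(\delta+\gamma)$. Fix $\gamma$ small, independently of $\delta$, so that an area at least $\pi/64$ remains.

Lemma~\ref{lem_sep} applies to each remaining trajectory. Since $y(0)\in B(1,1/4)$ and $h(0)$ is almost perpendicular to $y(0)$, we have $|\im h(0)|\gec\delta^2$. Both $y(0)$ and $y'(0)$ lie in $B(1,1/2)$, where $\nu_0$ is a fixed multiple of $\delta^6(1+y_2)$. Hence $|\nu_0(y'(0))-\nu_0(y(0))|\gec\delta^8$. By \eqref{jac}, the values of $\nu$ along these trajectories change only by a factor $1+O(\delta^{500})$, so
\[
|\nu(y(t_*)+h_*,t_*)-\nu(y(t_*),t_*)|\gec\delta^8 .
\]
Recall that $w=\psi$ in $B(0,\delta)$. With $h_0:=\ell h_*<\delta^{M/2}$ we conclude that
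\[
\|w(\cdot+h_0,t_*)-w(\cdot,t_*)\|_1\gec\Lambda\delta^8\ell^2\ge\delta^{428}.
\]
This proves \eqref{shift}.\qed

\subsection{Proof of Theorem~\ref{thm_infl}}\label{sec_3d}
Here constants may depend on $\omega^\circ$, $q$ and $n$. Let $v^\circ:=v[\omega^\circ]$, and identify $q(t)$ with its $z$-coordinate. Choose $d\in(0,1)$ such that $q(t)$ stays at distance at least $4d$ from $\supp\omega^\circ(t)$ on $[0,n]$. By symmetry and incompressibility, the linearization at $q(t)$ of the meridional velocity of $v^\circ$ is
\[
u_{\rm lin}=\dot q-2g(t)(z-q)+ig(t)r
\]
for some smooth real function $g$. Put $m(t):=\exp\int_0^tg$, and introduce the time $\mathsf t:=\int_0^tm$. We apply Proposition~\ref{prop} with
\[
T_1:=\mathsf t(1/n),\qquad T:=\mathsf t(n),\qquad\alpha(\mathsf t):=-\frac{3g(t)}{2m(t)},\qquad M:=40000n^2 .
\]
Set $R:=\delta^{-2002}$ and $\lambda:=\delta^{5000n}$. Define the planar variable $x$ and the function $w$ by
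\begin{equation}\label{lund}
z+ir=q(t)+i\lambda Rm+\lambda m^{-1/2}x,\qquad\oin^\theta(z+ir,t)=2\pi m\,w(x,\mathsf t).
\end{equation}
At $t=0$ this formula defines $\oin(0)\in\mathcal S$ from $w_0$. Let $\omega$ be the regular solution with data $\omega^\circ(0)+\oin(0)$, and let $v:=v[\omega]$. Let $\oout$ and $\oin$ be the two parts of the data, transported and stretched by $v$.

The field $\oin(0)$ is supported in a ring of volume $\lec\lambda^3R$ on which $r\sim\lambda R$. Interpolating between $L^2$ and $H^2$ gives
\[
\|\oin(0)\|_{H^{3/2-1/n}}\lec\delta^{-500}\lambda^{1/n}R^{1/2}\to0\qquad\text{as }\delta\to0 .
\]
This proves (i).

\medskip\noindent\textbf{Step 1. Reduction to the planar problem.}
Consider an initial subinterval of $[0,n]$ on which
\begin{equation}\label{boot3}
\supp w\subset B(0,2L),\qquad\supp\oout\subset\supp\omega^\circ+B(0,d).
\end{equation}
Since $\oout^\theta/r$ and $\oin^\theta/r$ are transported, on this subinterval
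\begin{equation}\label{Lp}
\|\oout\|_\infty\lec1,\qquad\|w\|_\infty\lec\delta^{-500},\qquad\|\oin\|_p\lec\delta^{-500}(\lambda^3R)^{1/p}.
\end{equation}
By \eqref{bs3}, $\|v[\oin]\|_2\lec\lambda^2$. Using this at $t=0$ in \eqref{ws}, we get
\begin{equation}\label{L2}
\|v-v^\circ\|_2+\|v[\oout]-v^\circ\|_2\lec\lambda^2 .
\end{equation}
The field $v[\oout]-v^\circ$ is harmonic in $B(q(t),3d)$, so it is $O(\lambda^2)$ in $C^1(B(q(t),d))$.

Let $u_{\rm in}$ and $u_{\rm out}$ be the meridional velocities of $v[\oin]$ and $v[\oout]$. By \eqref{cauchy}, the measure $\oin^\theta\ud z\ud r=2\pi\lambda^2w\ud x$ is carried by the meridional flow. Differentiating \eqref{lund} along a trajectory gives
\[
\frac{\mathrm dx}{\mathrm d\mathsf t}=K*w+\alpha\bar x+E,\qquad E:=\Big(\frac{u_{\rm in}}{\lambda m^{1/2}}-K*w\Big)+\frac{u_{\rm out}-u_{\rm lin}}{\lambda m^{1/2}} .
\]
By scaling, the first term of $E$ is the difference estimated in Lemma~\ref{lem_ring}, for a ring of radius $Rm^{3/2}$. For the second term we use the $C^1$ bound above, and Taylor's formula for $v^\circ$ at distance $O(\lambda R)$ from $q(t)$. In the variable $x$ this gives
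\[
\|E\|_{C^1(B(0,3L))}\lec R^{-1/2}\delta^{-500}+\lambda+\lambda R^2\lec\delta^{501}.
\]
Multiply $E$ by a cutoff supported in $B(0,3L)$ and equal to $1$ on $B(0,2L)$. Then $w$ satisfies \eqref{model}, and Proposition~\ref{prop} gives $\supp w\subset B(0,L)$.

By \eqref{bs3}, \eqref{Lp}, \eqref{L2} and the Gagliardo--Nirenberg inequality,
\[
\|v-v^\circ\|_\infty\lec\|v-v^\circ\|_2^{1/7}\|\nabla(v-v^\circ)\|_4^{6/7}\to0 .
\]
As $v^\circ$ is Lipschitz, the flows of $v$ and $v^\circ$ differ by $o(1)$. Both inclusions in \eqref{boot3} are thus improved, and so they hold on all of $[0,n]$.

\medskip\noindent\textbf{Step 2. Proof of (ii).}
The support of $\oin$ lies within $O(\lambda R)$ of $q(t)$, and $\|\oin\|_1+\|\oin\|_n\to0$ by \eqref{Lp}. So $v[\oin]$ is bounded in every $C^k$ on a fixed neighbourhood of $\supp\oout$. The usual energy estimate for $\p_t\oout+v\cdot\nabla\oout=\oout\cdot\nabla v$ then reads
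\[
\frac{\mathrm d}{\mathrm dt}\|\oout\|_{H^{n+1}}\lec\big(1+\|\oout\|_\infty+\|\nabla v[\oout]\|_\infty\big)\|\oout\|_{H^{n+1}} .
\]
By \eqref{bkm} and \eqref{Lp}, $\oout$ is bounded in $H^{n+1}$ uniformly in $\delta$. By \eqref{L2}, it tends to $\omega^\circ$ in $H^{-1}$. It therefore converges in $H^n$, uniformly on $[0,n]$. Its support is bounded, so it also converges in $L^1\cap L^n$. This proves (ii).

\medskip\noindent\textbf{Step 3. Proof of (iii).}
A shift of $x$ by the real number $h_0$ is a translation of $\R^3$ along the axis by $\lambda m^{-1/2}h_0\le\delta^{M/2}$. Such a translation preserves $e_\theta$. On the ring, the volume element is comparable to $\lambda^3R\ud x$, and $\omega=\oin$ in $B(q(t),3d)$. So \eqref{shift} gives, for all $t\in[1/n,n]$,
\[
[\omega(t)]_{1/n}\gec\delta^{-M/(2n)}\lambda^3R\,\delta^{500}\ge\delta^{500-5000n}.
\]
This exceeds $n$ for small $\delta$.\qed

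\section{Gluing}\label{sec_glue}

Let $v$ be a regular solution whose vorticity satisfies Theorem~\ref{thm_infl}(iii) for some $n$. The set $\{v(t):1/n\le t\le n\}$ is compact in $L^2$ and disjoint from $\mathcal K_n$. By \eqref{closed}, we can choose $d_n(v)\in(0,1/n)$ smaller than the distance between these two sets. Put
\[
\varrho_n(v):=d_n(v)\exp\Big(-\int_0^n\|\nabla v\|_\infty\Big).
\]
By \eqref{ws}, every admissible solution $\tilde v$ satisfies
\begin{equation}\label{trap}
\|\tilde v(0)-v(0)\|_2<\varrho_n(v)\quad\Longrightarrow\quad\|\tilde v(t)-v(t)\|_2\le d_n(v)\ \text{ for }t\le n .
\end{equation}

\subsection{Proof of Theorem~\ref{thm_main}}\mbox{}

\medskip\noindent\texttt{Step 1.} We construct $\omega_0$, and regular solutions $v^n$ satisfying (iii) with index $n$, such that
\begin{equation}\label{star}
\|v[\omega_0]-v^n(0)\|_2<\varrho_n(v^n)\qquad\text{for all large }n .
\end{equation}

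Take $n_0\ge4$ with $3/2-1/n_0\ge s$, and let $\omega^{n_0-1}:=0$. Put $q_n:=ne_3$ in case (a), and $q_n:=0$ in case (b). For $n\ge n_0$, let $\omega^n$ be given by Theorem~\ref{thm_infl} with $\omega^\circ=\omega^{n-1}$, $q=q_n$ and a tolerance $\varepsilon_n\le2^{-n}\min(\varepsilon,1)$. This is allowed because, by (i), all the data vanish near the axis. Let $v^n:=v[\omega^n]$, and let $q_n(t)$ be the trajectory of $q_n$ under $v^{n-1}$.

By (ii) and \eqref{bs3}, $v^n-v^{n-1}$ is $O(\varepsilon_n)$ in $L^2\cap L^\infty$ on $[0,n]$. We can therefore take $\varepsilon_n$ so small that
\[
\|v^n(0)-v^{n-1}(0)\|_2\le2^{-n}\varrho_j(v^j)\qquad\text{for }n_0\le j<n .
\]
In case (b) we can also ensure that $|q_{n+1}(t)-q_n(t)|\le2^{-n}$ on $[0,n]$. By (i), $\omega^n(0)$ converges in every $H^{s'}$, $s'<3/2$, to some $\omega_0$ with $\|\omega_0\|_{H^s}\le\varepsilon$. Summing the last display over $n>j$ gives \eqref{star}.

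\medskip\noindent\texttt{Step 2.} We pass to the limit.

By \eqref{star}, $v^j(0)\to v[\omega_0]$ in $L^2$. For fixed large $n$ and all large $j$ we thus have $\|v^j(0)-v^n(0)\|_2<\varrho_n(v^n)$. Then \eqref{trap} gives $\|v^j-v^n\|_2\le d_n(v^n)<1/n$ on $[0,n]$. So $(v^j)$ is Cauchy in $C([0,T];L^2)$ for every $T$. Its limit $v$ solves \eqref{euler} in distributions, has constant energy, and satisfies $\|v-v^n\|_2\le d_n(v^n)$ on $[0,n]$.

\medskip\noindent\texttt{Step 3.} We prove the loss of regularity.

Let $t>0$ and $\beta\in(0,1)$. For large $n$ we have $t\in[1/n,n]$ and $1/n\le\beta$. By Step~2 and the choice of $d_n$, $v(t)\notin\mathcal K_n$. Hence $\omega:=\curl v$ satisfies $[\omega(t)]_\beta\ge[\omega(t)]_{1/n}>n$. Letting $n\to\infty$ gives \eqref{loss}.

\medskip\noindent\texttt{Step 4.} We prove uniqueness.

Let $\tilde v$ be admissible on $[0,T]$ with $\tilde v(0)=v[\omega_0]$. By \eqref{trap} and \eqref{star}, $\|\tilde v-v^n\|_2\le1/n$ on $[0,T]$ for all large $n$. So $\tilde v=v$.

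\medskip\noindent\texttt{Step 5.} We check the remaining properties.

By (ii), $\omega^n$ converges in $C([0,T];L^p)$ for all $T$ and all $p\in[1,\infty)$. By \eqref{bs3}, $v^n$ converges in $C([0,T];L^\infty)$. Suppose that a compact set of space-time avoids the tubes $\{|x-q_n(t)|\le\varepsilon_n\}$ for all large $n$. By (ii), on this set $\omega^n-\omega^{n-1}$ agrees with a field whose $H^n$ norm is at most $2^{-n}$. So all spatial derivatives of $\omega^n$ converge uniformly there.

In case (a), the uniform bound on the velocities gives $|q_n(t)|\to\infty$ locally uniformly in $t$. Thus all spatial derivatives of $\omega$ are continuous in space-time. The same holds for $v$, because $-\Delta v=\curl\omega$, and then for $\p_t\omega$ by \eqref{vort}.

In case (b), the data are supported in the unit ball, and the velocity bound keeps the supports of $\omega^n$ uniformly bounded on $[0,T]$. The curves $q_n(t)$ converge locally uniformly to a curve $q_\infty(t)$, and $\omega(t)$ is smooth away from $q_\infty(t)$.\qed

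\subsection{Proof of Theorem~\ref{thm_gen}}
Steps~2--4 used only \eqref{star}. For $n\ge4$, let $\mathcal U_n$ be the set of $\omega_0\in X^s$ such that $\|v[\omega_0]-v(0)\|_2<\varrho_n(v)$ for some regular solution $v$ satisfying (iii) with index $n$. Every element of $\bigcap_n\mathcal U_n$ then has the required properties. By \eqref{bs3} the map $v[\,\cdot\,]\colon X^s\to L^2$ is continuous, so $\mathcal U_n$ is open.

By dilation and radial mollification, the elements of $\mathcal S$ supported in the open unit ball are dense in $X^s$. Given such an element, choose $q$ on the axis, inside the open ball and outside the support. Apply Theorem~\ref{thm_infl} with a small $\varepsilon$ and an index $n'\ge n$ such that $3/2-1/n'\ge s$. Since (iii) for $n'$ implies (iii) for $n$, we obtain an element of $\mathcal U_n$ within distance $\varepsilon$. So $\mathcal U_n$ is dense, and Baire's theorem completes the proof.\qed

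\subsection{Proof of Theorem~\ref{thm_2d}}
Now let $\mathcal S$ consist of the functions in $C_c^\infty(\R^2)$ with zero mean. They generate global smooth solutions of finite energy, with $v[f]=K*f/2\pi$. The statements \eqref{ws}--\eqref{bkm} remain valid, except for the first bound in \eqref{bs3}. In its place we have $\|v[f]\|_2\lec\|f\|_{4/3}$ when $f$ has zero mean and is supported in a unit disc.

We claim that Theorem~\ref{thm_infl} holds for any $q\notin\supp\omega^\circ(0)$, with (i) replaced by the following statement: $\omega(0)-\omega^\circ(0)$ is supported in $B(q,\varepsilon)$ and has $H^{1-1/n}$ norm at most $\varepsilon$. We may assume $\varepsilon<1$, and we let constants depend on $\varepsilon$.

The vorticity $\omega^\circ$ vanishes near $q(t)$, so $\nabla v^\circ(q(t),t)h=\alpha(t)\bar h$ for a smooth $\alpha$. Apply Proposition~\ref{prop} with this $\alpha$, $T_1=1/n$ and $T=n$, keeping $M$ and $\lambda$ as in Section~\ref{sec_3d}. Replace \eqref{lund} by
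\[
\oin(q(t)+\lambda x,t)=2\pi w(x,t).
\]
To keep the mean zero, fix a smooth probability density $\eta_0$ compactly supported in $B(q,\varepsilon)\setminus\{q\}$, and take $\oout(0):=\omega^\circ(0)-\eta_0\int\oin(0)$. In the definition of $d$ and in \eqref{boot3}, add to $\supp\omega^\circ$ the image of $\supp\eta_0$ under the flow of $v^\circ$.

We now have $\|\oin(0)\|_{H^{1-1/n}}\lec\delta^{-500}\lambda^{1/n}$ and $\|\oin\|_p\lec\delta^{-500}\lambda^{2/p}$. By \eqref{ws} and \eqref{bs2},
\[
\|v-v^\circ\|_2+\|v[\oin]\|_4\lec\delta^{-500}\lambda^{3/2}.
\]
The harmonic field $v[\oout]-v^\circ$ obeys the same bound in $C^1(B(q(t),d))$. There is no ring error, so
\[
\|E\|_{C^1(B(0,3L))}\lec\lambda+\delta^{-500}\lambda^{1/2}\lec\delta^{501}.
\]
Moreover $v\to v^\circ$ uniformly, by interpolation with the $L^4$ bound on the gradients, and $\oout=\omega-\oin\to\omega^\circ$ in $H^{-1}$. Steps~1--3 of Section~\ref{sec_3d} now apply, with $\lambda^2$ in place of $\lambda^3R$. This proves the claim.

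The proofs of Theorem~\ref{thm_main}(a), with $q_n:=ne_1$, and of Theorem~\ref{thm_gen} need the $L^2$ bound on $v[\,\cdot\,]$ only at $t=0$. There it is applied to functions of zero mean supported in unit discs. So both proofs carry over.\qed

\end{document}
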